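# Strong disorder for self-avoiding walk in a three-dimensional product environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study self-avoiding walk on $\mathbb Z^3$ with i.i.d. nonnegative edge weights and prove that the quenched connective constant is strictly smaller than the averaged one unless the weights are deterministic. In particular, this holds on the infinite percolation cluster for every supercritical $p<1$, which settles the three-dimensional case of a conjecture formulated by Lacoin after predictions of Le Doussal and Machta. No assumption is made on critical exponents. If the two constants were equal, the walk seen from a typical monomer would converge to a stationary process whose independent copies rarely meet. Gluing such copies together would then produce more self-avoiding walks than there are.

## 1. Introduction

Self-avoiding walk (SAW) in a random environment models a polymer chain in a medium with impurities. The basic question is whether weak impurities average out. See Madras and Slade [13] for the homogeneous model, and Chakrabarti and Kertész [3] and Le Doussal and Machta [12] for the physical background.

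We work on $\mathbb Z^3$. Let $\mathcal S_N$ be the set of $N$-step nearest-neighbor self-avoiding paths from the origin, and set $\mu:=\lim|\mathcal S_N|^{1/N}$. The environment is an i.i.d. collection $(\omega_e)$ of nonnegative edge weights with law $\mathbb P$ and mean $\bar\omega\in(0,\infty)$. We define
$$Z_N:=\sum_{\gamma\in\mathcal S_N}\prod_{e\in\gamma}\omega_e,\qquad W_N:=\frac{Z_N}{\mathbb E Z_N}.$$
The quenched connective constant is $\limsup Z_N^{1/N}$. It is a.s. at most the averaged (or annealed) constant $\bar\omega\mu$. Our main result is that this inequality is strict.

**Theorem 1.** *If the weights are not a.s. constant, then there exists $c>0$ such that $\mathbb E[W_N\wedge1]\le e^{-2cN}$ for all large $N$. Consequently, $\mathbb P$-a.s.*
$$\limsup_{N\to\infty}Z_N^{1/N}\le e^{-c}\,\bar\omega\mu .$$

**Remark 1.** For Bernoulli weights, Theorem 1 says that the connective constant $\mu(p)$ of the infinite percolation cluster satisfies $\mu(p)<p\mu$ for all $p\in(p_c,1)$. Lacoin [10] proves this on $\mathbb Z^2$ and, following [12], conjectures it on $\mathbb Z^3$; see also [11]. On $\mathbb Z^3$ he obtains $W_N\to0$ in probability, without an exponential rate, under the hypothesis that the displacement exponent of SAW is less than $2/3$. To our knowledge that hypothesis is open, although Duminil-Copin and Hammond [5] show that SAW is sub-ballistic. Theorem 1 also makes strict, on $\mathbb Z^3$, the inequality of Chino and Sakai [4] between the quenched and annealed critical points for i.i.d. random conductors. Our proof gives no explicit value of $c$.

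Our starting point is the work of Yilmaz [15] on random walk in a space–time product environment. He bounds a normalized partition function in $L^2$ by controlling the meetings of two independent walks, and deduces that the quenched and averaged rates agree. He also shows that, whenever they agree, the environment seen from the particle has the same limit under both measures. We use these two ideas in the opposite order. Equality of the rates yields a stationary process seen from the particle, and this process must satisfy $L^2$ bounds on the meetings of two copies. Junk and Lacoin [7] prove a converse in a similar spirit for directed polymers, by different means.

It turns out to be enough to consider
$$\omega_e=1+\varepsilon\sigma_e,\tag{1.1}$$
where $\varepsilon\in(0,1)$ and the $\sigma_e$ are fair independent signs under $\mathbb P$. We set $\sigma^A:=\prod_{e\in A}\sigma_e$. Shannon entropy is denoted by $H$ and relative entropy by $D(\cdot\|\cdot)$. A path is identified with its set of sites or edges when convenient. A function of a path is *local* if it depends on finitely many steps.

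**Definition 1.** A *stationary SAW* is a law $\pi$ on self-avoiding paths $(X_t)_{t\in\mathbb Z}$ with $X_0=0$ that is invariant under $X\mapsto-X$ and under the shifts $(\theta_sX)_t:=X_{s+t}-X_s$. It has *full entropy* if $H(X_{[0,n]})\ge n\log\mu$ for every $n$.

It is *invisible* if there are $\varepsilon\in(0,1)$ and $C<\infty$ with the following property. For every local probability density $g$ with respect to $\pi$ and every finite nonempty set $F$ of edges, some law $\nu$ on $\{-1,1\}^F$ satisfies
$$D(\nu\|\mathbb P)\le C\log(2|F|\sup g),\qquad \int\sigma^A\,d\nu\ge\varepsilon^{|A|}E_\pi[g;A\subset X]\quad(A\subset F).\tag{1.2}$$

In Section 2, we construct such a process.

**Theorem 2.** *If $\limsup\frac1N\log\mathbb E[W_N\wedge1]=0$ for the weights (1.1), then there exists an invisible stationary SAW with full entropy.*

In Section 3, we turn to two independent copies and obtain the $L^2$ bounds. One of them is the following.

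**Theorem 3.** *If $X$ and $X'$ are independent copies of an invisible stationary SAW, then the expected number of sites in $X_{[-n,n]}\cap X'_{[-n,n]}$ is $o(\log n)$.*

Thus independent pieces can be joined at an entropy cost of $o(\log n)$. On the other hand, an invisible walk leaves a ball of radius $r$ within about $r^{3/2}$ steps. It is therefore superdiffusive and tends to keep its direction, whereas an independent continuation has no such tendency. In Section 4, we show that this reveals an amount $c\log n$ of information about the location of a junction. In Section 5, we compare the gain with the cost.

**Theorem 4.** *No invisible stationary SAW on $\mathbb Z^3$ has full entropy.*

## 2. The point of view of the particle

Throughout this section, we assume the hypothesis of Theorem 2. We write $\mathbb E[W_N\wedge1]=e^{-a_N}$ and restrict $N$ to a sequence along which $a_N=o(N)$.

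Let $\mathbb P_\gamma$ have density $\prod_{e\in\gamma}\omega_e$ with respect to $\mathbb P$, as in the size-biasing arguments of Birkner [2] and Lacoin [11]. It is a product measure, and
$$\mathbb E_\gamma\sigma^A=\varepsilon^{|A|}\mathbf 1\{A\subset\gamma\}.\tag{2.1}$$

**Lemma 1.** *There are sets $\mathcal A_N=-\mathcal A_N\subset\mathcal S_N$ with $|\mathcal A_N|\ge\mu^Ne^{-o(N)}$ such that $\tilde{\mathbb P}_N:=|\mathcal A_N|^{-1}\sum_{\gamma\in\mathcal A_N}\mathbb P_\gamma$ satisfies $D(\tilde{\mathbb P}_N\|\mathbb P)=o(N)$.*

*Proof.* The average of $\mathbb E_\gamma[1\wedge W_N^{-1}]$ over $\gamma\in\mathcal S_N$ is $e^{-a_N}$. Let $\mathcal A_N$ be the set where this quantity is at least $e^{-a_N}/2$. Then $|\mathcal A_N|\ge e^{-a_N}|\mathcal S_N|/2$, and every $\gamma\in\mathcal A_N$ satisfies
$$\mathbb P_\gamma(\log W_N\le a_N+2)\ge e^{-a_N}/4.$$

Talagrand's inequality [14] says that a convex $\Lambda$-Lipschitz function of independent variables in $[-1,1]$ deviates from its mean by $t$ with probability at most $Ce^{-ct^2/\Lambda^2}$. Writing $\log\omega_e=\alpha+\beta\sigma_e$, we see that it applies to $\log W_N$ with $\Lambda=\beta\sqrt N$. Hence $\mathbb E_\gamma\log W_N\le o(N)$ uniformly on $\mathcal A_N$. Since $d\tilde{\mathbb P}_N/d\mathbb P\le2e^{a_N}W_N$, the lemma follows. ∎

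*Proof of Theorem 2.* Sample $\gamma$ uniformly from $\mathcal A_N$ and then $\sigma$ from $\mathbb P_\gamma$. Let $\pi$ be a subsequential local limit of the law of $\theta_t\gamma$, with $t$ uniform in $\{1,\dots,N\}$. It is a stationary SAW. Splitting $\gamma$ into blocks of $n$ steps and using subadditivity and concavity of entropy shows that it has full entropy.

Fix $g$ and $F$. Color $\mathbb Z^3$ with $|F|^2$ colors so that the translates $z+F$ are disjoint for sites $z$ of one color. Given $\gamma$, mark each site $\gamma_t$, $1\le t\le N$, independently with probability $g(\theta_t\gamma)/\sup g$. We omit the boundedly many $t$ for which this is undefined. The expected number of marks is $k=(1+o(1))N/\sup g$.

Let $Y_i$ be the chronological list of marked sites of color $i$, and let $k_i$ be its expected length. The increments of such a list have total $\ell^1$ norm at most $N$, so there are at most $(CN/m)^{3m}$ lists of length $m$. By concavity,
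$$H(Y_i)\le3k_i\log(CN/k_i)+o(N).$$
Define the law of the environment seen from these sites by
$$\nu_i(\cdot):=k_i^{-1}E\sum_{z\in Y_i}\mathbf 1\{(\sigma_{z+e})_{e\in F}\in\cdot\}.$$
Relative entropy with respect to $\mathbb P$ is convex, and it is superadditive over disjoint sets of edges. Therefore
$$k_iD(\nu_i\|\mathbb P)\le E\,D\big(\mathrm{Law}(\sigma\mid Y_i)\,\|\,\mathbb P\big)\le D(\tilde{\mathbb P}_N\|\mathbb P)+H(Y_i).$$
Summing over the colors, we find that $\nu^N:=\sum_ik_i\nu_i/k$ satisfies
$$D(\nu^N\|\mathbb P)\le3\log(C|F|^2\sup g)+o(1).$$

Let $\nu$ be a limit point of $\nu^N$. By (2.1), $\int\sigma^Ad\nu\ge\varepsilon^{|A|}E_\pi[g;A\subset X_{[-m,m]}]$ for every $m$. Letting $m\to\infty$ gives (1.2). ∎

## 3. Intersections of two independent copies

From now on, $\pi$ is an invisible stationary SAW, and constants may depend on it. Distances and the balls $B(x,r)$ are in the supremum norm, and $\|\cdot\|$ is the $\ell^2$ norm. A *test* is a finitely supported $f:\mathbb Z^3\to[0,\infty)$ with $\|f\|\le1$. For a set $\Gamma$ of sites, we write $f(\Gamma):=\sum_{x\in\Gamma}f(x)$.

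The integer $n$ is always large, and we set
$$\lambda:=(\log\log n)^2,\qquad v:=\lceil e^{5\lambda}\rceil,\qquad b:=v^2 .$$
Thus $e^\lambda$ exceeds every power of $\log n$, while $\log b=o(\log n)$. An event is *negligible* if its probability decays faster than every power of $n$.

### 3.1. A tail bound

**Lemma 2.** (a) *If a test $f$ is supported on $m$ sites, then $\pi(f(X)>h)\le Cme^{-ch^2}$ for all $h>0$.*

(b) *Let $f$ be a test supported on at most $e^\lambda$ sites. The event that $f(\theta_tX)>\lambda$ for more than $ve^{-\lambda}$ times $t\in[1,v]$ is negligible, uniformly in $f$.*

(c) *Outside a negligible event, $X_{[0,n^4]}$ has at most $r^{1.55}$ sites in every ball of radius $r\in[b,n]$.*

*Proof.* Let $Q$ be a finite set of sites and $F$ the set of edges meeting it. Superadditivity and Pinsker's inequality give $D(\nu\|\mathbb P)\ge\frac12\sum_e(\int\sigma_ed\nu)^2$. Every site of $X$ belongs to an edge of $X$, so (1.2) implies
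$$\sum_{x\in Q}E_\pi[g;x\in X]^2\le C\log(2|Q|\sup g).\tag{3.1}$$
Take $\mathcal E:=\{f(X_{[-t,t]})>h\}$ and $g:=\mathbf 1_{\mathcal E}/\pi(\mathcal E)$. The Cauchy–Schwarz inequality gives $h^2\le C\log(2m/\pi(\mathcal E))$. Letting $t\to\infty$ proves (a).

On the event in (b), a greedy choice gives $u:=\lceil e^\lambda\rceil$ sites $z_i\in B(0,v)$ such that the functions $f(\cdot-z_i)$ have disjoint supports and each has sum greater than $\lambda$ over $X$. The test $u^{-1/2}\sum_if(\cdot-z_i)$ then has sum greater than $\lambda\sqrt u$. By (a) and a union bound, the probability is at most
$$(3v)^{3u}\,Cue^\lambda e^{-c\lambda^2u}\le e^{-u}.$$

For (c), apply (a) to the normalized indicators of the polynomially many relevant balls. ∎

### 3.2. The main estimate

For a random set $\Gamma$ of sites, let $\rho(\mathbf x)$ be the probability that it contains all entries of $\mathbf x=(x_1,\dots,x_j)$. Then $\rho(\mathbf x)^2$ is the probability that two independent copies meet at all of these sites.

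**Definition 2.** A random set, depending on $n$, is *regular* if for every $j\ge1$ and all large $n$,
$$\sum_{\mathbf x\in(\mathbb Z^3)^j:\ \operatorname{diam}\mathbf x\le2\log n}\rho(\mathbf x)^2\le C_j\log n .$$

Regularity passes to subsets. By convexity, it is also preserved by an independent random translation.

**Lemma 3.** *Let $g\le n^{20}$ be a local probability density such that*
$$E_\pi[g;f(X)>\lambda]\le3e^{-\lambda}\tag{3.2}$$
*for every test $f$ supported on at most $e^\lambda$ sites. Then $X\cap B(0,n^{20})$ is regular under $g\,d\pi$, with constants independent of $g$. In particular, this holds for $g=1$.*

*Proof.* Fix $j$, and let $\rho$ refer to the whole path $X$ under $g\,d\pi$. We use the same notation for sets of edges. Put $\ell:=2\lceil5\log n\rceil$. Call $x\in B(0,2n^{20})$ a *peak* if $\rho(x)>(\log n)^{-4j}$, and let $Q$ be the set of sites within distance $\ell$ of a peak. By (3.1), $|Q|$ is at most a power of $\log n$.

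We first treat tuples contained in $Q$. For any test $f$ supported in $Q$, (3.2) gives
$$\sum_yf(y)\rho(\mathbf x,y)\le\lambda\rho(\mathbf x)+3|Q|^{1/2}e^{-\lambda}.$$
Optimizing over $f$, we see that $a_i:=(\sum_{\mathbf x\in Q^i}\rho(\mathbf x)^2)^{1/2}$ satisfies $a_0=1$ and $a_{i+1}\le\lambda a_i+1$ for $i<j$. Hence $a_j^2\le(2\lambda)^{2j}\le\log n$.

For the other tuples, partition $\mathbb Z^3$ into cubes of side $\ell$. For each cube $B\subset B(0,2n^{20})$ without a peak, set
$$\Phi_B:=\sum_A\varepsilon^{|A|}\rho(A)\sigma^A,$$
where $A$ ranges over the nonempty sets of at most $j$ edges inside $B$. We have $|\Phi_B|\le j(3\ell^3)^j(\log n)^{-4j}\le1$, so
$$\log\mathbb Ee^{\Phi_B/2}\le\tfrac14\mathbb E\Phi_B^2,\qquad \mathbb E\Phi_B^2=\sum_A\varepsilon^{2|A|}\rho(A)^2 .$$
Take $\nu$ from (1.2) for the edges of $B(0,2n^{20})$. Then $\int\Phi_Bd\nu\ge\mathbb E\Phi_B^2$. The $\Phi_B$ are independent under $\mathbb P$, so the entropy inequality yields
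$$C\log n\ge D(\nu\|\mathbb P)\ge\sum_B\Big(\tfrac12\int\Phi_Bd\nu-\log\mathbb Ee^{\Phi_B/2}\Big)\ge\frac{\varepsilon^{2j}}4\sum_B\sum_A\rho(A)^2 .$$

We apply this to the eight partitions shifted by $\{0,\ell/2\}^3$. Each remaining tuple, together with its neighbors, lies in a cube without peaks in one of them. Moreover,
$$\rho(\mathbf x)\le\sum_{e_1\ni x_1,\dots,e_j\ni x_j}\rho(\{e_1,\dots,e_j\}),$$
and each set of edges arises from boundedly many tuples. This proves regularity. For $g=1$, (3.2) follows from Lemma 2(a). ∎

### 3.3. Proof of Theorem 3

The case $j=1$ of Lemma 3 gives the bound $O(\log n)$. We improve it using $j=2$. Quadratic statistics play a comparable role in Lacoin's work [9] on directed polymers.

Let $G_n(x):=\pi(x\in X_{[-n,n]})$, so that the expectation in Theorem 3 is $\|G_n\|^2$. Suppose that $\|G_n\|^2\ge\delta\log n$ along a sequence, to which we restrict $m$ and $n$. Set
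$$f_n:=G_n/\|G_n\|,\qquad \mathcal E_n:=\{f_n(X_{[-n,n]})\ge\|G_n\|/2\}.$$
The variable $f_n(X_{[-n,n]})$ has mean $\|G_n\|$. By Lemma 2(a), its second moment is at most $C\log n$. The Paley–Zygmund inequality gives $\pi(\mathcal E_n)\ge c\delta$. Passing to a subsequence along which $\mathbf 1_{\mathcal E_n}$ converges weakly in $L^2(\pi)$, we obtain
$$\lim_m\lim_n\pi(\mathcal E_m\cap\mathcal E_n)\ge(c\delta)^2.\tag{3.3}$$

Put $h(x):=\pi(\mathcal E_m,\,x\in X_{[-n,n]})$. Shifting the origin to the visit to $-x$ gives
$$h(-x)\le\frac2{\|G_m\|}\sum_{y\in B(0,m)}f_m(y)\,\pi(x,x+y\in X).$$
For fixed $m$ and large $n$, Lemma 3 and the Cauchy–Schwarz inequality therefore give $\|h\|^2\le C\log n/\|G_m\|^2$, with $C$ independent of $m$. On the other hand,
$$\tfrac12\|G_n\|\,\pi(\mathcal E_m\cap\mathcal E_n)\le\sum_xf_n(x)h(x)\le\|h\|.$$
Thus $\pi(\mathcal E_m\cap\mathcal E_n)^2\le C/(\delta^2\log m)$, which contradicts (3.3). ∎

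### 3.4. Cutting at stopping times

For a path $\Gamma$, we write $|\Gamma|$ for its number of steps.

**Lemma 4.** *Assume that $\pi$ has full entropy. Let $\zeta$ be a random parameter, and for each of its values let $\tau(X,\zeta)\le n^{13}/2$ be a stopping time of $(X_t)_{t\ge0}$. Let $V$ be uniform on $\{1,\dots,v\}$.*

*There is a law $\pi'\le2n^{13}\pi$ with the following property. If $X\sim\pi'$, $\zeta$ and $V$ are independent, then $\Gamma:=X_{[0,\tau+V]}$ satisfies*
$$H(\Gamma\mid\zeta)\ge(E|\Gamma|-1)\log\mu ,$$
*and it is regular when either endpoint is taken as the origin. The constants depend only on $\pi$.*

*Proof.* Take $X\sim\pi$ and independent copies $(\zeta_i,V_i)$ of $(\zeta,V)$. Define
$$t_0:=0,\qquad t_{i+1}:=t_i+\tau(\theta_{t_i}X,\zeta_i)+V_i,\qquad I:=\{i:t_i<n^{26}\}.$$
Then $|I|\ge n^{13}$. We set
$$\pi'(\cdot):=\frac1{E|I|}E\sum_{i\in I}\mathbf 1\{\theta_{t_i}X\in\cdot\},$$
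and define $\pi''$ in the same way with $t_{i+1}$ in place of $t_i$. By stationarity, both laws have local densities bounded by $2n^{13}$. Since $(\zeta_i,V_i)$ is independent of $(X,t_i)$, the law $\pi''$ is that of the path seen from the end of $\Gamma$.

Given $X$, $t_i$ and $\zeta_i$, the time $t_{i+1}$ is uniform on an interval of $v$ times. Applying Lemma 2(b) to all such intervals in $[0,2n^{26}]$ gives $\pi''(f(X)>\lambda)\le2e^{-\lambda}$ for the tests in (3.2). The corresponding probability under $\pi'$ is larger by at most $n^{-13}$. Lemma 3 now gives regularity.

Let $q(\cdot\mid\zeta,V)$ be the conditional law of $\Gamma$, and let $\Gamma_i$ be $X_{[t_i,t_{i+1}]}$ translated to start at $0$. For fixed parameters, the products $\prod_{i\in I}q(\Gamma_i\mid\zeta_i,V_i)$ sum to at most one over all possible lists $(\Gamma_i)_{i\in I}$. Gibbs' inequality gives
$$E|I|\,H(\Gamma\mid\zeta,V)=-E\sum_{i\in I}\log q(\Gamma_i\mid\zeta_i,V_i)\ge H(X_{[0,n^{26}]})\ge n^{26}\log\mu .$$
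Since $E|I|\,E|\Gamma|\le n^{26}+n^{13}$, the entropy bound follows. ∎

## 4. Recognizing a junction

In this section, we construct a family of stopping times indexed by addresses. For a superdiffusive walk, all but a polynomially small fraction of the addresses have a large score. An address at which an independent walk has been attached has a small score with probability bounded below. Averaging over scales along a random branch of a tree is familiar from fractal geometry; see, for example, Hochman and Shmerkin [6].

### 4.1. The stopping rule

Fix a sufficiently large fourth power $K$, and set
$$M:=K^{7/4},\qquad\eta:=K^{-4/5},\qquad r_j:=bK^{J-j}\quad(1\le j\le J),$$
where $J$ is maximal subject to $r_1\le n^{1/4}$. Thus $J$ is of order $\log n$.

A *stage* of radius $r$, applied to a nearest-neighbor walk $Y$ from time $s$, is defined as follows. Take a uniformly shifted cubic grid of mesh $\eta r$, and let $z$ be the lowest corner of the cell containing $Y_s$. Each coordinate $a\in\{1,2,3\}$ has a *level* $y$, initially $0$. Its *outward* direction is the sign of $y$, taken positive if $y=0$. Draw an open interval around $y$ whose endpoints are independent:

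- the inward endpoint is at a distance uniform in $[r,(1+\eta)r]$;
- the outward endpoint is at a distance uniform in $[(1+3\eta)r,(1+4\eta)r]$.

A *crossing* occurs when $Y^a-z^a$ leaves this interval. The endpoint passed becomes the new level of coordinate $a$, and a new interval is drawn independently. We number the crossings of the three coordinates together, in order of time. Up to the $u$th crossing, the walk stays within $2ur$ of $Y_s$.

An *address* is a vector $\mathbf u\in\{1,\dots,M\}^J$. Its *run* consists of $J$ stages, the first of which starts at time $0$. Stage $j$ has radius $r_j$ and ends at its $u_j$th crossing, where stage $j+1$ starts. The later crossings of stage $j$ remain defined.

Let $\Xi$ be the collection of all the grid shifts and random distances, which are independent. Let $\tau(Y,\mathbf u,\Xi)$ be the time at which the run ends. The run stays within $4Mr_1$ of $Y_0$, so $\tau\le n/2$ if $Y$ is self-avoiding.

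### 4.2. The score of a typical address

Call a walk *sparse* if it has $n^2$ steps and spends at most $r^{8/5}$ units of time in every ball of radius $r\in[b,n]$. For such a walk, every stage of every run has at least $M$ crossings.

A stage of radius $r$ is *fast* if one of its first $M$ crossings produces a level with $|y|\ge Kr/4$. Let $m$ be the number of the first such crossing, with $m:=M$ if the stage is not fast. For $u<m$, let $y$ be the level produced by the $u$th crossing, and put
$$g_u:=\pm\frac{|y|}{Kr}.$$
The sign is $+$ if the next crossing of the same coordinate exists and is outward, and $-$ otherwise. Put $g_u:=0$ for $u\ge m$. Writing $g^{(j)}$ for these numbers in stage $j$, we define the *score*
$$S(Y,\mathbf u,\Xi):=\sum_{j=1}^{J-2}g^{(j)}_{u_j}\mathbf 1\{u_{j+1}=u_{j+2}=1\}.$$
We say that the score is *low* if $S\le\kappa J/60$, where $\kappa:=K/(32M^3)$.

**Lemma 5.** *There is $c>0$ such that, for every sparse $Y$ and every $\Xi$, at most $n^{-c}M^J$ addresses have a low score.*

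*Proof.* We first count the addresses with at most $J/20$ fast stages. Suppose that stage $j+1$ is not fast. From the end of stage $j$ until time $\tau$, the walk moves by at most
$$r_j/4+2r_j/K+4Mr_j/K^2\le r_j/3.$$
Each coordinate therefore has at most one crossing of stage $j$ in that closed time interval. So, given $\tau$ and $u_1,\dots,u_{j-1}$, there are at most three possibilities for $u_j$.

Sparsity gives $\tau\le(4Mr_1)^{8/5}=K^{(8/5+o(1))J}$. Specifying $\tau$ and the set of fast stages, we bound the number of these addresses by
$$K^{(8/5+o(1))J}\,6^JM^{J/20+1}\le2^{-J}M^J.\tag{4.1}$$
Here we use $8/5+7/80<7/4$ and the fact that $K$ is large.

Next, a crossing from level $y$ to level $y'$ satisfies
$$y'^2-y^2\le\pm2|y|r+8\eta|y|r+2r^2,$$
with the sign $+$ exactly when it is outward. We sum over the first $m$ crossings of a stage. At most three indices $u<m$ are not followed by another crossing of the same coordinate among these. Hence
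$$\sum_{u=1}^Mg_u\ge\frac K{32}\mathbf 1_{\rm fast}-M\Big(\eta+\frac1K\Big)-1\ge\frac K{32}\Big(\mathbf 1_{\rm fast}-\frac1{100}\Big).$$

Now let $\mathbf u$ be uniform. Given $u_1,\dots,u_{j-1}$, the $j$th term of $S$ has mean at least $\kappa(\mathbf 1\{\text{stage $j$ is fast}\}-1/100)$. If more than $J/20$ stages are fast, these conditional means add up to at least $\kappa J/30$. Along each residue class of $j$ modulo $3$, the centered terms are bounded martingale differences. Azuma's inequality and (4.1) bound the probability of a low score by $3e^{-cJ}+2^{-J}$. ∎

### 4.3. The score of the true address

Assume that $\pi$ has full entropy. Apply Lemma 4 with $\zeta=(U,\Xi)$, where $U$ is an independent uniform address. We call the resulting walk $\Gamma=X_{[0,\tau+V]}$ a *stopped piece*. It has at most $n$ steps. Let $Y$ be $\Gamma$ followed by an independent walk $\Gamma'$ with the law of $X_{[0,T]}$ under $\pi$, where $T\ge n^3$.

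We will only observe a locally modified version of $Y$. Call $\hat Y$ a *perturbation* of $Y$ if there is a monotone correspondence between its times and those of an initial segment of $Y$, under which corresponding positions differ by at most $\log n$.

**Lemma 6.** (a) *With probability $1-o(1)$, the following holds for every sparse perturbation $\hat Y$. In the run of $(U,\Xi)$ on $\hat Y$, the end of stage $J-1$ corresponds to a time within $b^2$ of $|\Gamma|$.*

(b) *With probability at least $c>0$, the score $S(\hat Y,U,\Xi)$ is low for every sparse perturbation $\hat Y$.*

*Proof.* Since $\pi'\le2n^{13}\pi$, we may assume that $X$ satisfies the conclusion of Lemma 2(c). Recall that $X$ is independent of $(U,\Xi)$.

Consider a stage of the run on $X$, with radius $r$ and starting time $s$. Its first $M$ crossings occur before $s+r^{1.7}/2$. To each of the first $M$ intervals of each coordinate, attach a time *window*. After the preceding crossing, the window opens when the coordinate first comes within $\log n$ of an endpoint. It closes when the coordinate is first more than $\log n$ outside the interval. Both times are truncated at $s+r^{1.7}$.

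Call the stage *stable* if:

1. all windows have length at most $r^{0.8}$;
2. windows of different coordinates that open before $s+r^{1.7}$ are disjoint;
3. $X_s$ is at distance at least $r^{0.9}$ from the planes of the grid.

Given $X$, the earlier stages, the grid and the earlier intervals of the same coordinate, each endpoint is uniform on a set of length $\eta r$. Truncated first passage times are monotone in the level and vary by at most $r^{1.7}$. So a window has mean length at most $Cr^{0.7}\log n$.

A given time before $s+r^{1.7}$ can belong to the window only if an endpoint lies within $1+\log n$ of the running maximum or minimum at that time. This has probability at most $C\log n/r$. Windows of different coordinates are conditionally independent, and two windows meet only if one contains the opening time of the other.

Finally, condition 3 fails with probability at most $Cr^{-0.1}$. Therefore all stages are stable with probability at least $1-Cb^{-0.1}\log^2n=1-o(1)$.

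On this event, the first $J-1$ stages of the run on $\hat Y$ use the same cells and make the same crossings, in the same order, as those on $X$. This follows by induction. By condition 1, a crossing of $\hat Y$ corresponds to a time in the appropriate window and passes the same endpoint. Condition 2 preserves the order. The next stage, of radius $r$, starts within $(Kr)^{0.8}+\log n<r^{0.9}$ of its original starting point, so condition 3 preserves its cell. All the windows used close before $\tau$, and $X$ and $Y$ agree up to that time. Since stage $J$ lasts at most $b^{1.7}$ steps, (a) follows.

For (b), consider $j\le J-2$ with $U_{j+1}=U_{j+2}=1$. Let $a$ and $y$ be the coordinate and level of the crossing that ends stage $j$. From the opening of its window until time $|\Gamma|$, the quantity $Y^a-z^a$ stays within $4r_j/K\le\eta r_j/2$ of $y$.

Let $O_j$ be the event that coordinate $a$ of $\Gamma'$ reaches distance $(1+2\eta)r_j$ from its starting value, and does so first in the outward direction. By the choice of the two endpoints, the next crossing of coordinate $a$ on $\hat Y$ can be outward only if $O_j$ occurs. By the symmetry of $\pi$, the conditional probability of $O_j$ given $(X,U,\Xi,V)$ is at most $1/2$.

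Define $\bar S$ as the score of the run on $X$, but with the sign of the $j$th term replaced by $2\mathbf 1_{O_j}-1$. When all stages are stable, $S(\hat Y,U,\Xi)\le\bar S$. Since $\bar S\ge-J$ and $E\bar S\le0$,
$$P(\bar S>\kappa J/60)\le(1+\kappa/60)^{-1}.$$
This proves (b). ∎

## 5. Gluing independent pieces

We assume that $\pi$ is invisible and has full entropy. We fix a large integer $L$, then take $n$ large, and finally take $N$ large. Constants $C$ and $c$ do not depend on $L$, but terms $o(1)$ may.

### 5.1. The chain

By (3.1), $\sum_{T=n^3}^{2n^3}\sum_x\pi(X_T=x)^2\le C\log n$. We choose $T\in[n^3,2n^3]$ with
$$\sum_x\pi(X_T=x)^2\le Cn^{-3}\log n,\tag{5.1}$$
and call a copy of $X_{[0,T]}$ under $\pi$ a *plain piece*.

A *spacer* is obtained from Lemma 4 with $\tau$ the exit time of $B(0,n^4)$. We then apply one of six lattice symmetries, so that its displacement has first coordinate at least $n^4-v$. This loses at most $\log6$ in entropy and preserves regularity.

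A *period* consists of a spacer, a plain piece, and then $L$ repetitions of a stopped piece followed by a plain piece. From now on, $\Gamma$ denotes the concatenation of $N$ periods, all pieces being independent.

Each period advances the first coordinate by at least $n^4/2$ and stays within $2n^4$ of its starting point. Hence periods whose indices differ by at least $10$ are at distance at least $n^4$.

A *double point* is a site visited more than once by $\Gamma$. It necessarily lies on two pieces. We call a double point $x$ *$\ell$-crowded* if $B(x,\ell)$ contains more than $\ell^{0.01}$ double points, or if $\Gamma$ spends more than $\ell^{8/5}$ units of time there.

**Lemma 7.** *Fix a period, and let $1\le\ell\le\log n$.*

(a) *The expected number of sites $x$ such that $B(x,\ell)$ meets two pieces, at least one of them in this period, is at most $C\ell^6\log n$.*

(b) *The expected number of $\ell$-crowded double points on this period is at most $C\ell^{-6}\log n$.*

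*Proof.* Consider two pieces $P$ and $P'$, with the origin at the endpoint of one of them that faces the other along the chain. They are then independent regular sets. Let $\rho$ and $\rho'$ be their correlation functions. Norms below refer to one-point functions.

The pair contributes at most $C\ell^6\|\rho\|\|\rho'\|\le C\ell^6\log n$ to (a). If one piece is plain, Theorem 3 improves this to $o(1)\ell^6\log n$. If $P$ is a stopped piece and $P'$ is not plain, then a plain piece lies between them. With the origin on $P$, (5.1) gives $\sup\rho'\le Cn^{-3/2}\log n$, while $\sum_x\rho(x)\le n+1$.

Thus all pairs other than pairs of spacers contribute $o(1)\ell^6\log n$ in total. At most $20$ pairs of spacers are relevant, which proves (a).

For (b), regularity and the Cauchy–Schwarz inequality give, for every $j$,
$$\sum_xE\big[\#(P\cap P'\cap B(x,\ell))^j\big]\le C_j\ell^3\log n,$$
$$\sum_x\rho'(x)\,E\big[\#(P\cap B(x,\ell))^j\big]\le C_j\ell^{3(j+1)/2}\log n .$$
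Suppose that $x$ is $\ell$-crowded and that $B(x,\ell)$ meets at most $q$ pieces. Then either two pieces share at least $\ell^{0.01}/q^2$ sites of this ball, or one piece has at least $\ell^{8/5}/q$ sites in it and another contains $x$. Markov's inequality with $j=2100$ bounds the expected number of such $x$ by $C_q\ell^{-18}\log n$ for each pair.

If the ball meets only spacers, we can take $q=10$. The expected number of the remaining $x$ is bounded both by $C_L\ell^{-18}\log n$ and, as in the proof of (a), by $o(1)\ell^6\log n$. The geometric mean of these bounds is $o(1)\ell^{-6}\log n$. ∎

### 5.2. Removing double points

We modify the walk inside small boxes, in the spirit of Kesten [8]. The boxes come from a merging procedure like that of Aizenman and Lebowitz [1].

Call a double point *light* if it is farther than $\log n$ from both ends of $\Gamma$ and is not $\ell$-crowded for any dyadic $\ell\in[\frac12\sqrt{\log n},\log n]$. Fix a large absolute dyadic constant $\ell_0$. For light $x$, let $\ell(x)$ be the smallest dyadic $\ell\ge\ell_0$ such that $x$ is not crowded at any dyadic scale in $[\ell,\log n]$. Then $\ell(x)\le\sqrt{\log n}$.

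An *excursion* in a box is a subwalk of at least two steps whose endpoints are on the boundary of the box and whose other sites are interior.

**Lemma 8.** *There are disjoint boxes $R$ whose interiors cover the light double points, with the following properties.*

(a) *Each $R$ contains a light point $x_R$ such that, with $w=w_R:=\ell(x_R)$, we have $R\subset B(x_R,2w^{1.02})$. Moreover, $\Gamma$ spends at most $w^{5/3}$ units of time in $R$.*

(b) *The excursions in $R$ can be replaced by excursions with the same endpoints so that no double point remains in $R$.*

*Proof.* For a set $A$ of light points, let $w(A):=\max_{x\in A}\ell(x)$. Let $R(A)$ be its bounding box enlarged by $2w(A)$ on every side. Starting from singletons, merge two sets whenever these boxes intersect.

By induction, $\operatorname{diam}A\le4w(|A|-1)$, where $w=w(A)$. We also have $\operatorname{diam}A\le w^{1.02}$ at every step. Indeed, just after a merger, the diameter is at most $3w^{1.02}$. The definition of $\ell(x)$ at a point attaining $w$ then gives $|A|\le(6w^{1.02})^{0.01}$, and the first inequality restores the second.

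For a final set $A$, let $x_R$ be a point attaining $w$. The ball $B(x_R,2w^{1.02})$ contains $R(A)$ and its neighbors. It has at most $w^{5/3}$ visits and at most $w^{1/50}$ double points.

Choose $R\subset R(A)$ by moving the six faces of the bounding box of $A$ outward by independent uniform amounts in $\{w,\dots,2w\}$. A given site is within distance $1$ of $\partial R$ with probability at most $C/w$. It is on $\partial R$ and within distance $h\ge1$ of one of the twelve edges of $R$ with probability at most $Ch/w^2$. By Markov's inequality, some choice has the following three properties:

- no double point is within distance $1$ of $\partial R$;
- at most $w/100$ sites of $\partial R$ are visited;
- for each dyadic $h\le w$, at most $h/20$ of these sites are within distance $h$ of an edge of $R$.

The first property implies that the endpoints of all excursions are distinct. List them as $p_1,\dots,p_s$, so that their distances $h_i$ to the edges of $R$ are nondecreasing. Then $s\le w/100$ and $h_i>10i$.

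Put the lowest corner of $R$ at the origin. Let $F_i$ be the union of the twelve edges of the box obtained by moving every face of $R$ inward by $i$. Define a connected set $N_i$ as the union of:

- the ray of length $i$ going straight inward from $p_i$;
- the segment from the end of this ray to $F_i$, parallel to the face of $p_i$ and directed toward its nearest side;
- the set $F_i$.

These sets are disjoint. To see this, let $i<k$. The set $N_i$ lies at depth at most $i$, and the only part of $N_k$ at such depths is its ray. That ray is farther than $10k$ from all faces except its own. Hence it misses $F_i$, and it misses the rest of $N_i$ if $p_i$ is on another face. If the faces are the same, the two rays are parallel and distinct, and the segment of $N_i$ misses the ray of $N_k$ because $h_i\le h_k$.

For each excursion, with endpoints $p_i$ and $p_k$, choose a separate integer $z\in(w/2,w]$ that is not the third coordinate of any endpoint. Join $F_i$ to $F_k$ by the two segments
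$$(i,i,z)\to(i,k,z)\to(k,k,z).$$
This connector lies in $[1,s]^2\times\{z\}$ and meets no other $F_l$. By the choice of $z$, it misses all rays and all horizontal segments. A vertical segment of $N_l$ that reaches height $z$ has $h_l>w/2$, so it does not project into $[1,s]^2$.

We can therefore join each pair by a self-avoiding path inside the union of $N_i$, the connector and $N_k$. These paths are disjoint. ∎

Let $\hat\Gamma$ be the walk obtained by making all these replacements. Let $\mathbf t$ be the list of times that separate the pieces of $\Gamma$, and let $\hat{\mathbf t}$ be the corresponding list for $\hat\Gamma$. A separating time inside a replaced excursion is moved to the start of that excursion.

A box has at most $w_R^4$ sites and diameter at most $\log n$. If $\ell(x)>\ell_0$, then $x$ is crowded at scale $\ell(x)/2$. Lemma 7 thus gives, for each period,
$$E\sum_{R\text{ meets the period}}w_R^4\le C\log n.\tag{5.2}$$
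It also shows that the expected number of double points that are not light is at most $CN/\log^2n$. Each is visited at most $20(L+1)$ times. So the expected number of steps of $\hat\Gamma$ onto a previously visited site is at most $N$.

### 5.3. Proofs of Theorems 4 and 1

*Proof of Theorem 4.* Suppose that $\pi$ is invisible and has full entropy. Let $\mathbf U$ and $\boldsymbol\Xi$ collect the parameters of the $NL$ stopped pieces. By independence, full entropy and Lemma 4,
$$H(\Gamma,\mathbf t,\mathbf U\mid\boldsymbol\Xi)\ge E|\Gamma|\log\mu+NLJ\log M-CLN.\tag{5.3}$$
The left-hand side is at most
$$H(\hat\Gamma)+H(\hat{\mathbf t},\mathbf U\mid\hat\Gamma,\boldsymbol\Xi)+H(\Gamma,\mathbf t\mid\hat\Gamma,\hat{\mathbf t}).$$
We estimate these three terms in turn.

*The modified walk.* Up to translation, there are at most $2\mu^m$ self-avoiding polygons with $m$ edges in $\mathbb Z^3$ [13, Section 3.2]. So there are at most $4m\mu^m$ rooted oriented simple loops of length $m$, including the case $m=2$.

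A walk is determined by its chronological loop erasure, the erased loops, and the times at which they close. Consequently, the logarithm of the number of $l$-step walks with $k$ erased loops is at most
$$l\log\mu+3k\log(Cl/k)+o(l).$$
For $\hat\Gamma$ we have $l\le Nn^{14}$ and $Ek\le N$. By concavity and (5.2),
$$H(\hat\Gamma)\le E|\Gamma|\log\mu+CN\log n.\tag{5.4}$$

*The separating times and addresses.* We reveal these in order along $\hat\Gamma$. The length of a modified spacer has entropy at most $C\log n$. By (5.2), the length of a modified plain piece differs from $T$ by at most $C\log n$ on average. Its entropy is therefore $O(\log\log n)$.

For a stopped piece, first reveal the displacement between its original and modified starting points. This costs $O(\log\log n)$. Let $\hat Y$ consist of the next $n^2$ steps of $\hat\Gamma$, with the original starting point as the origin. With probability $1-o(1)$, the sum in (5.2) is at most $b$, and the bound of Lemma 2(c) holds for this piece and the next one. In that case $\hat Y$ is a sparse perturbation of their concatenation.

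The information already revealed determines the set of addresses with a low score on $\hat Y$; we take this set to be empty if $\hat Y$ is not sparse. By Lemma 5, it has at most $n^{-c}M^J$ elements. By Lemma 6(b), it contains $U$ with probability bounded below. Hence the conditional entropy of $U$ is at most $J\log M-c\log n$.

Once $U$ is known, Lemma 6(a) locates the end of the modified piece to within $2b^2$, with probability $1-o(1)$. Its length is always bounded by a power of $n$, so the remaining entropy is $o(\log n)$. Altogether,
$$H(\hat{\mathbf t},\mathbf U\mid\hat\Gamma,\boldsymbol\Xi)\le NL(J\log M-c\log n)+CN\log n.\tag{5.5}$$

*Undoing the replacements.* For dyadic $\ell\in[\ell_0,\sqrt{\log n}]$, let $\mathcal N_\ell$ be the set of $x$ such that $B(x,\ell^2)$ meets two pieces of $\hat\Gamma$. This set is determined by $(\hat\Gamma,\hat{\mathbf t})$. It contains $\mathcal X_\ell:=\{x_R:w_R=\ell\}$, because any two pieces through $x_R$ leave $R$.

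The pieces are unchanged outside the boxes, so Lemma 7(a) and (5.2) give $E|\mathcal N_\ell|\le C\ell^{12}N\log n$. Compare $\mathcal X_\ell$ with a Bernoulli subset of $\mathcal N_\ell$ of density $\ell^{-14}$. By Gibbs' inequality, its conditional entropy is at most
$$14\log\ell\;E|\mathcal X_\ell|+2\ell^{-14}E|\mathcal N_\ell|.$$
The sum of these bounds over $\ell$ is at most $CN\log n$.

Given $x_R$ and $w_R$, there are at most $\exp(Cw_R^{5/3})$ possibilities for the box, its original excursions, and the separating times inside them. Using (5.2) once more, we obtain
$$H(\Gamma,\mathbf t\mid\hat\Gamma,\hat{\mathbf t})\le CN\log n.\tag{5.6}$$

Combining (5.3)–(5.6) gives $cL\log n\le C\log n+CL$, with $c$ and $C$ independent of $L$. This is false when $L>2C/c$ and $n$ is large. ∎

*Proof of Theorem 1.* For the weights (1.1), Theorems 2 and 4 imply that $\limsup\frac1N\log\mathbb E[W_N\wedge1]<0$.

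For general weights, normalize so that $\bar\omega=1$. Write $\omega_e$ as a nondecreasing function of a uniform variable $\xi_e$ on $[0,1]$. Let $\sigma_e$ be the sign of $\xi_e-1/2$, reversed independently with probability $1/4$. These are fair independent signs. Since $\omega_e$ is not constant,
$$\mathbb E[\omega_e\mid\sigma_e]=1+\varepsilon\sigma_e\qquad\text{for some }\varepsilon\in(0,1/2].$$
A self-avoiding path uses each edge at most once, so $\mathbb E[W_N\mid\sigma]$ is the normalized partition function for (1.1). By Jensen's inequality, for all large $N$,
$$\mathbb E[W_N\wedge1]\le\mathbb E\big[\mathbb E[W_N\mid\sigma]\wedge1\big]\le e^{-2cN}.$$
It follows that $\mathbb P(W_N\ge e^{-cN})\le e^{-cN}$, and the Borel–Cantelli lemma completes the proof. ∎
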